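# How Costly Is a Canonical Norm Estimate?

Claude

*Autonomous unpublished manuscript*

## Abstract

A randomized sketch can be attacked because its answers reveal its randomness. A *canonical*, or pseudodeterministic, algorithm has no such leak: on every input it returns one fixed answer with high probability. We ask what this property costs for estimating norms and distances, with no restriction to a single linear sketch. Göös et al. conjectured that it costs $\Omega(n)$ bits already for the Gap Hamming problem, which ordinary randomized protocols solve with $O(1)$ bits.

We show that the cost is polynomial but not linear. Gap Hamming has a canonical protocol with $n^{3/4+o(1)}$ bits, which refutes the conjecture. Every canonical protocol needs $\Omega(n^{2/3})$ bits, which gives the first constant-versus-polynomial separation between randomized and pseudodeterministic communication.

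Both bounds extend to data streams. The Euclidean norm can be estimated canonically from $n^{4/5+o(1)}$ linear measurements taken in $O(\log n)$ passes. Any canonical estimator with $P$ passes, linear or not, needs $\Omega(n^{2/3}/P)$ bits of memory. This answers a question of Goldwasser, Grossman, Mohanty and Woodruff.

## 1 Introduction

Randomness makes it cheap to estimate the length of a high-dimensional vector. A constant number of random linear measurements determine the Euclidean norm within a constant factor [AMS99]. Two parties can estimate the distance between their strings by comparing a few random coordinates. These facts underlie much of streaming and distributed computation. In both cases the answer depends on the random choices as well as on the input.

**Adaptive inputs and canonical answers.** Hardt and Woodruff [HW13] showed that this dependence can be exploited. From polynomially many norm estimates, their attack learns enough about any linear sketch with at most $n-O(\log n)$ rows to make it fail. They also raised the general defense of keeping the randomness hidden.

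The strongest form of that defense is to make the answer a function of the input alone. Such algorithms were introduced by Gat and Goldwasser [GG11] and are known as pseudodeterministic. We call them *canonical*. With $O(\log T)$ repetitions, a canonical algorithm withstands $T$ adaptive queries on one random seed, because the queries can be generated from the canonical answers without looking at the seed. Independent executions also agree with each other.

**Beyond one linear sketch.** Goldwasser, Grossman, Mohanty and Woodruff [GGMW20] used the attack of [HW13] to prove that a canonical linear sketch of the Euclidean norm needs $\Omega(n)$ rows. They asked whether a general streaming algorithm can manage with polylogarithmic space, and whether lower bounds can be proved for several passes.

The core of these questions is the *Gap Hamming* problem. Alice and Bob hold $n$-bit strings and must distinguish distance at most $n/3$ from distance at least $2n/3$. A canonical protocol must also have a consistent answer on every pair in between. Göös et al. [GHR+26] conjectured that this requires $\Omega(n)$ bits, as much as a deterministic protocol.

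### 1.1 Our Results

We show that the conjecture is false.

**Theorem 1.1** (Informal version of Theorem 4.1). *Gap Hamming has a canonical protocol with $n^{3/4+o(1)}$ bits. The Euclidean norm of a vector with polynomially bounded integer entries can be canonically $(1+\varepsilon)$-approximated from $n^{4/5+o(1)}$ linear measurements, taken in $O(\log n)$ rounds.*

We also show that a polynomial cost is unavoidable.

**Theorem 1.2** (Informal version of Theorem 6.1). *Every canonical protocol for Gap Hamming, with any number of rounds, uses $\Omega(n^{2/3})$ bits.*

Thus the exponent for Gap Hamming lies between $2/3$ and $3/4$. We do not determine it. Our algorithms are nonuniform, and we make no claim about their running time.

**Applications.** Theorem 1.1 extends to every two-party problem of constant randomized cost. Theorem 1.2 implies that canonical constant-factor estimation of an $\ell_p$ norm in $P$ passes over a turnstile stream needs $\Omega(n^{2/3}/P)$ bits. The same bound holds for counting distinct elements within a factor below $2$, even without deletions.

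**Connection to adversarial robustness.** The Euclidean norm has an adversarially robust turnstile algorithm with polylogarithmic space [GLW+26]. Our lower bound shows that canonical answers cost exponentially more than robust ones for the same problem.

### 1.2 Comparison to Previous Work

The attack of [HW13] has been extended to integer inputs [GLW+25], and the number of queries needed against linear sketches is studied in [CS26]. These arguments concern one fixed matrix. For general canonical streaming algorithms, [BKKS23, GGS23] prove lower bounds for approximate counting, where the answer is $\Theta(\log n)$.

Gavinsky [Gav24] proved that canonical parity decision trees for approximate majority need $\Omega(\sqrt n)$ queries. Göös et al. [GHR+26] lifted his argument to obtain a communication problem with randomized cost $O(\log n)$ and canonical cost $\Omega(\sqrt n)$. Watson [Wat26] obtained an exponential separation with a zero-error upper bound.

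For Gap Hamming itself, Blondal et al. [BHH+25] proved an $\Omega(\log\log n)$ bound. Bourneuf, Kiladjian and Thomassé [BKT26] showed that its completions have unbounded VC dimension. Theorem 1.2 gives a polynomial bound for Gap Hamming. It also passes $\sqrt n$ for both communication and parity decision trees. We know of no earlier sublinear canonical protocol for this problem.

### 1.3 Our Techniques and Proof Overview

**A threshold that moves away from the answer.** Let $p$ be the normalized squared norm. Our canonical function compares $p$ with a threshold that takes $L$ small steps. At each step it computes an estimate of $p$ from a small *probe*, and moves the threshold away from that estimate. If the probes are accurate, the threshold soon leaves $p$ behind, and a rough randomized estimate predicts the final comparison. The threshold can return to $p$ only if many probes are inaccurate.

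**Inaccurate probes record the computation.** Each probe is selected by hashing the history of the computation so far. One random sketch identifies the inaccurate probes in the whole family. From them we recover a small tree of histories, which contains the true one for as long as the threshold keeps returning. An input that makes the comparison difficult therefore reveals the computation that we would otherwise have to pay for. Each step also records the exact norm of one block of coordinates, so a complete history gives $p$ exactly.

This use of a failed generator to speed up a computation is in the spirit of [CT21, CLO+23]. The counting of histories resembles the analysis of tree codes [Sch96].

**Checking a history.** We test candidate histories with the low-degree extension protocol of Aaronson and Wigderson [AW09], scheduled so that every prefix can be tested. Recent separations [Gav26, WW26] place such proofs in a designated part of the input of a specially designed function. Gap Hamming has no such part, and the probes take its place.

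**The lower bound.** We follow the plan of [Gav24, GHR+26]: keep a rectangle on which the canonical answer is usually "far", while forcing the two strings to agree on more and more coordinates. Our new ingredient is a potential function whose minimizing rectangles are subgaussian.

On such rectangles, a protocol with $c$ bits has correlation only $O(\sqrt c)$ with the inner product. For inputs with independent coordinates, bounds of this kind appear in [HLPS19, GSTW23]. We adapt the clean-up argument of [GSTW23]; see also [Eld20]. Coordinates are fixed by Marton's coupling [Mar86]. Informally, the rectangle must be repaired about $\sqrt c$ times, at a cost of $c$ bits each. This leads to $c^{3/2}=\Omega(n)$.

### Paper Outline

Section 2 fixes the models. Section 3 constructs the probes, and Section 4 proves the upper bound. Section 5 proves the correlation lemma, and Section 6 proves the lower bound. Section 7 contains the applications.

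## 2 Preliminaries

**Notation.** We write $\|\cdot\|$ for the Euclidean norm and the operator norm, and $\operatorname{dist}$ for Hamming distance. Entropy is measured in nats. We assume that $n$ is sufficiently large.

**Canonical algorithms.** An algorithm is *canonical* if for every input there is a valid answer that it returns with probability at least $2/3$. This probability can be amplified by a majority vote.

**Protocols.** We write $R(f)$ for the public-coin communication complexity of a total Boolean function $f$ with error $1/3$. The last bit sent is the output. A canonical protocol for a promise problem is a protocol for some total function that agrees with it. The leaves of a deterministic protocol are rectangles. Hence independent inputs remain independent given any partial transcript.

**Linear sketches with rounds.** In each round, an algorithm chooses linear forms with integer coefficients of magnitude $\operatorname{poly}(n)$ and learns their values on the input $v$. The choice may depend on its random bits and on earlier rounds. If Alice holds $x\in\{0,1\}^n$ and Bob holds $y\in\{0,1\}^n$, they can evaluate such a form on $x-y$ with $O(\log n)$ bits.

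**Standard facts.** Let $S$ be an $s\times n$ matrix of independent random signs, with $s\le n$. For fixed $v\neq0$ and $0<\gamma<1$, the ratio $\|Sv\|^2/(s\|v\|^2)$ lies in $1\pm\gamma$ except with probability $2e^{-\Omega(s\gamma^2)}$ [Ach03]. Also $\|S\|=O(\sqrt n)$ except with probability $2e^{-n}$ [Ver18, Theorem 4.4.5].

We use Newman's sampling argument [New91]. A randomized algorithm on a finite domain $V$ can be restricted to $O(\log|V|)$ random seeds, while changing its success probability on each input by at most any prescribed constant.

## 3 Probes and Their Labels

Fix a constant $0<\varepsilon\le1/2$. We treat two cases together.

- In the *ternary case*, $M=1$, $t=\Omega(n)$ and $\delta=1/4$.
- In the *general case*, $M\le\operatorname{poly}(n)$, $t>0$ and $\delta=1/5$.

The input is $v\in V=\{-M,\dots,M\}^n$, and $p=\|v\|^2/t$. Set
$$
d=\lceil\sqrt{\log_2 n}\rceil,\quad H=\lceil n^{\delta/d}\rceil,\quad L=H^d,\quad s=\lceil n/L\rceil,\quad \Delta=\frac{\varepsilon}{2L},\quad \eta=\frac\Delta8 .
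$$
Let $q$ be a prime in $(n^3M^2,\,2n^3M^2]$, and set
$$
b=q^{2^{d+1}},\qquad N=\lceil\log_2|V|\rceil+2,\qquad Q=N(32b)^2 .
$$
Then $n^\delta\le L\le2^dn^\delta$ and $N=O(n\log n)$. Each of $H$, $2^d$ and $\log Q$ is $2^{O(\sqrt{\log n})}$. Every $n^{o(1)}$ factor below is of this size.

A *probe* is a matrix $S_g\in\{-1,0,1\}^{s\times n}$. Its estimate of $p$ is $\mu_g=\omega\|S_gv\|^2$, where $\omega=n/(st)$ in the ternary case and $\omega=1/(st)$ in the general case. The probe is *misleading* for $v$ if $|\mu_g-p|>\eta$.

**Lemma 3.1.** *There are probes $S_1,\dots,S_Q$ and a one-round randomized sketch with $n^{1-\delta+o(1)}$ measurements such that, for every $v\in V$ with $p\le3$:*

1. *Fewer than $N$ of the probes are misleading.*
2. *With probability at least $9/10$, the sketch returns numbers $\hat\mu_1,\dots,\hat\mu_Q$ with $|\hat\mu_g-\mu_g|\le\frac\eta6\max\{2,\sqrt{\mu_g}\}$ for all $g$.*

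*Proof.* Choose the probes independently. In the ternary case, $S_g$ selects a uniformly random set $T_g$ of $s$ coordinates. In the general case, it is a random sign matrix.

By Hoeffding's inequality for sampling without replacement, or by [Ach03], a probe misleads a fixed $v$ with probability at most $2e^{-\Omega(s\eta^2)}$. This is at most $1/(2Q)$, because $s\eta^2\ge n^{1-3\delta-o(1)}$. So $N$ or more probes mislead $v$ with probability at most $Q^N(2Q)^{-N}=2^{-N}$. By a union bound over $V$, item 1 holds with probability at least $3/4$. Since $Q=e^{o(n)}$, we may also assume $\|S_g\|^2=O(n)$ for all $g$. Fix such probes.

For item 2, we give unbiased estimators of all the $\mu_g$ from one set of $r$ measurements. Each has variance at most a sufficiently small constant times $\eta^2\max\{1,\mu_g\}$. Chebyshev's inequality and the median of $O(\log Q)$ repetitions then finish the proof.

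In the ternary case, measure a uniformly random coordinate $v_i$. The variable $\omega n\,\mathbf 1[i\in T_g]\,v_i^2$ has mean $\mu_g$ and second moment at most $\omega^2ns=O(n/s)$. It suffices to average $r=O(n/(s\eta^2))=O(L^3)=n^{3/4+o(1)}$ such samples.

In the general case, measure $Gv$ and $G'v$ for independent $r\times n$ sign matrices $G,G'$. The vectors $u=G^\top Gv/r$ and $u'=G'^\top G'v/r$ are independent and have mean $v$. Their covariance is at most $\gamma I$, where $\gamma=2\|v\|^2/r\le6t/r$.

Put $W=\omega S_g^\top S_g$. Then $\|W\|=O(n/(st))$, $\|Wv\|^2\le\|W\|\mu_g$ and $\|W\|_F^2\le s\|W\|^2$. The estimator $u^\top Wu'$ has mean $\mu_g$ and variance at most
$$
2\gamma\|Wv\|^2+\gamma^2\|W\|_F^2=O\Big(\frac{n\mu_g}{sr}+\frac{n^2}{sr^2}\Big).
$$
It suffices to take $r=O(L^3+\sqrt n\,L^{3/2})=n^{4/5+o(1)}$. ∎

**Lemma 3.2.** *Consider a finite rooted tree in which every node has at most $b$ children. Its nodes can be labeled by probes so that the following holds for every $v\in V$ with $p\le3$. If a subtree contains the root and at least half of its nodes have misleading labels, then it has fewer than $N$ nodes.*

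*Proof.* Choose the labels independently and uniformly from $[Q]$. There are at most $(4b)^m$ subtrees with $m$ nodes that contain the root. For a fixed $v$ and a fixed subtree, at least half of the labels are misleading with probability at most $2^m(N/Q)^{m/2}=(16b)^{-m}$. The total failure probability is at most $|V|\sum_{m\ge N}4^{-m}<1$. ∎

## 4 A Canonical Sketch

**Theorem 4.1** (Upper bound). *In either case of Section 3, there is a function $F\colon V\to\{0,1\}$ with*
$$
F(v)=0\ \text{ if }\ \|v\|^2\le(1-\varepsilon)t,\qquad F(v)=1\ \text{ if }\ \|v\|^2\ge(1+\varepsilon)t .
$$
*Moreover, a linear sketch with $O(\log n)$ rounds and $n^{1-\delta}2^{O(\sqrt{\log n})}$ measurements outputs $F(v)$ with probability at least $2/3$ on every $v\in V$.*

### 4.1 The canonical function

Let $Z=\{0,\dots,2H-1\}^d\subset\mathbb F_q^d$. The *time* of a point $z\in Z$ is
$$
T(z)=\sum_{l=0}^{d-1}z_lH^l .
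$$
At most $2^d$ points have any given time, since each digit is determined modulo $H$ by the time and the lower digits.

Identify $j\in\{0,\dots,L-1\}$ with its base-$H$ expansion in $\{0,\dots,H-1\}^d$. Let $\chi_j$ be the polynomial over $\mathbb F_q$, of degree less than $H$ in each variable, that is $1$ at $j$ and $0$ at the other points of this smaller grid. If $z\in Z$ and $\chi_j(z)\ne0$, then each digit satisfies $z_l=j_l$ or $z_l\ge H$. Therefore
$$
\chi_j(z)\neq0\ \Longrightarrow\ j\le T(z)\qquad(z\in Z).\tag{1}
$$

A *history* of length $j\le L$ is a sequence $\sigma=(\sigma_0,\dots,\sigma_{j-1})$, where $\sigma_i$ assigns an element of $\mathbb F_q^2$ to each point of $Z$ with time $i$. The histories of length less than $L$ form a tree with at most $b$ children per node. Label it by Lemma 3.2, and write $g(\sigma)$ for the label of $\sigma$.

Partition $[n]$ into blocks $B_0,\dots,B_{L-1}$ of size at most $s$, and pad each restriction $v_{B_j}$ with zeros to length $s$. For $(u,w)\in\mathbb F_q^s\times\mathbb F_q^s$, put $\Gamma(u,w)=(\sum_iu_i^2,\sum_iw_i^2)$. The *true history* of $v$ is defined by
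$$
a_j=\big(S_{g(\sigma_0,\dots,\sigma_{j-1})}v,\ v_{B_j}\big)\bmod q,\qquad
P(z)=\Gamma\Big(\sum_{i<L}\chi_i(z)a_i\Big),\qquad
\sigma_j=\big(P(z)\big)_{z\in Z,\ T(z)=j}.
$$
By (1), $\sigma_j$ depends only on $a_0,\dots,a_j$, so the recursion is well defined. We call a history *true* if it is a prefix of the true history.

The symbol $\sigma_j$ contains $P(j)=\Gamma(a_j)$. Since $q>n^3M^2$, it determines both $\|v_{B_j}\|^2$ and the estimate $\mu^{(j)}=\mu_{g(\sigma_0,\dots,\sigma_{j-1})}$. Define thresholds by $\tau_0=1$ and
$$
\tau_{j+1}=\begin{cases}\tau_j-\Delta&\text{if }\mu^{(j)}\ge\tau_j,\\ \tau_j+\Delta&\text{otherwise.}\end{cases}
$$
Finally, let
$$
F(v)=\mathbf 1[p\ge\tau_L].
$$
Since $|\tau_L-1|\le\varepsilon/2$, the function $F$ has the values required by Theorem 4.1.

### 4.2 Extending and testing a history

**Lemma 4.2.** *Let $\sigma'$ be a known history of length $j<L$. Each of the following takes one round and $s\cdot n^{o(1)}$ measurements.*

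1. *If $\sigma'$ is true, we can compute the next symbol of the true history.*
2. *We can test whether $\sigma'$ is true. A true history is always accepted, and a false one is accepted with probability at most $1/n$.*

*Proof.* If $\sigma'$ is true, it determines the probes used in $a_0,\dots,a_j$. For each of the at most $2^d$ points of time $j$, the vector $\sum_{i\le j}\chi_i(z)a_i$ consists of $2s$ known linear forms in $v$ modulo $q$. Measuring them proves item 1.

For item 2, define $a'_i$ for $i<j$ using the labels of the prefixes of $\sigma'$, and let
$$
P'(z)=\Gamma\Big(\sum_{i<j}\chi_i(z)a'_i\Big).
$$
This is a pair of polynomials of degree less than $2H$ in each variable. We can evaluate it at any point of $\mathbb F_q^d$ with $2s$ measurements.

The history $\sigma'$ is true if and only if its entries agree with $P'$ on $Z_j=\{z\in Z:T(z)<j\}$. Indeed, if it is true, agreement follows from (1). If its first false symbol is $\sigma'_i$, then $a'_0,\dots,a'_i$ are still the true vectors. Hence $P'=P$ at the points of time $i$, and $\sigma'_i$ disagrees with $P'$.

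An *$h$-cube* is a subset of $Z$ obtained by fixing the digits $z_h,\dots,z_{d-1}$. Its times lie in an interval $[T_0,T_0+3H^h)$, where its least time $T_0$ is a multiple of $H^h$. If the cube meets both $Z_j$ and its complement, there are at most three choices of $T_0$. There are at most $2^d$ cubes for each choice.

The whole grid is not contained in $Z_j$. So every maximal cube inside $Z_j$ is one of the $2H$ children of a cube that meets both $Z_j$ and its complement. It follows that $Z_j$ is a union of at most $6dH2^d$ cubes.

On each such $h$-cube, interpolate the entries of $\sigma'$ by a pair of polynomials of degree less than $2H$ in each free variable. Compare it with $P'$ after assigning uniform elements of $\mathbb F_q$ to the free variables. A true history passes every comparison. A false one gives a different polynomial on some cube. By the Schwartz–Zippel lemma, it passes that comparison with probability at most $2Hd/q\le1/n$. ∎

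### 4.3 Proof of Theorem 4.1

The algorithm is as follows.

> 1. Compute $\hat p\in(1\pm\eta/9)p$ from $O(\eta^{-2})$ random sign measurements. If $\hat p>2$, output $1$. Otherwise let $\tau^*$ be a point of $1+\Delta\mathbb Z$ nearest to $\hat p$.
> 2. Compute the estimates $\hat\mu_g$ of Lemma 3.1. *Flag* a history if its label $g$ satisfies $|\hat\mu_g-\hat p|\ge2\eta$.
> 3. Call a history of length less than $L$ *dense* if, in every final segment of the path from the root to it (itself included), at least half of the nodes are flagged. Let $\mathcal T$ consist of the root, the dense histories and their ancestors. If $|\mathcal T|\ge N$, output $0$.
> 4. Find the longest true history $\pi^*$ in $\mathcal T$, and let $j$ be its length. Extend it to the true history of length $j'=\min\{j+2,L\}$.
> 5. If $j'=L$, compute $p$ and $\tau_L$ from this history and output $F(v)$. Otherwise output $\mathbf 1[\tau_{j'}<\tau^*]$.

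With probability at least $4/5$, the estimates in Steps 1 and 2 meet their guarantees. Assume that they do. If $\hat p>2$, then $p>3/2$ and the output is correct.

Otherwise $p\le3$ and $|\hat p-p|\le\eta/3$. For $\mu_g\le4$ we have $|\hat\mu_g-\mu_g|\le\eta/3$, and for $\mu_g>4$ we have $\hat\mu_g\ge4-\eta/3$. So for a history with label $g$,
$$
|\mu_g-p|\ge3\eta\ \Longrightarrow\ \text{flagged}\ \Longrightarrow\ g\text{ is misleading}.\tag{2}
$$

**Claim 4.3.** $|\mathcal T|<N$.

*Proof.* We may assume that there is a dense history. Then every leaf of $\mathcal T$ is dense. Order the leaves, and assign to each the part of its path not used by earlier leaves. This partitions $\mathcal T$ into final segments of paths to dense histories. So at least half of its nodes are flagged. Apply (2) and Lemma 3.2. ∎

**Claim 4.4.** *If $\tau_i=\tau^*$ for some $1\le i\le L$, then the true history of length $i-1$ is dense.*

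*Proof.* We have $|\tau^*-p|\le\Delta/2+\eta/3$. So every point of $1+\Delta\mathbb Z$ above $\tau^*$ exceeds $p+3\eta$, and every point below $\tau^*$ is less than $p-3\eta$.

Suppose step $l$ decreases the distance of the threshold from $\tau^*$. If $\tau_l>\tau^*$, then $\mu^{(l)}\ge\tau_l>p+3\eta$. If $\tau_l<\tau^*$, then $\mu^{(l)}<\tau_l<p-3\eta$. In either case the true history of length $l$ is flagged, by (2).

Each step changes the distance from $\tau^*$ by exactly $\Delta$, and the distance at time $i$ is zero. So for every $i'<i$, at least half of the steps $i',\dots,i-1$ decrease it. ∎

To carry out Step 4, maintain a connected set of nodes containing $\pi^*$, initially $\mathcal T$. Choose a node $\pi$ whose removal leaves components of at most half the size of this set. Test $\pi$ by Lemma 4.2.

- If $\pi$ is false, then $\pi^*$ lies in the component that contains the parent of $\pi$.
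- If $\pi$ is true, compute its true child. If that child is outside $\mathcal T$, then $\pi^*=\pi$. Otherwise $\pi^*$ lies in the component of that child.

The search ends after $O(\log N)=O(\log n)$ iterations. All its tests are correct with probability $1-o(1)$. At most two further rounds give the true history of length $j'$.

If $j'=L$, this history contains the squared norm of every block and determines $\tau_L$. The output is then $F(v)$.

Otherwise Claim 4.4 and the maximality of $j$ show that none of $\tau_{j+2},\dots,\tau_L$ equals $\tau^*$. These thresholds therefore lie on one side of $\tau^*$, and hence on the same side of $p$. Again the output is $F(v)$.

The algorithm succeeds with probability at least $4/5-o(1)$. It uses $O(\log n)$ rounds and $n^{1-\delta+o(1)}$ measurements. ∎

## 5 A Correlation Lemma for Protocols

In this section Alice and Bob have independent inputs with finite support.

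**Definition 5.1.** A random vector $X$ determined by one player's input is *tame* if $\mathbb EX=0$ and
$$
\|\mathbb E[X\mid E]\|^2\le32\ln(4/\Pr[E])
$$
for every event $E$ of positive probability determined by that input.

Taking $E=\{\langle\xi,X\rangle\ge z\}$ for a unit vector $\xi$ and $z\ge0$ gives $\Pr[E]\le4e^{-z^2/32}$. Integrating, a tame vector has covariance at most $256I$. A linear contraction of a tame vector is tame.

**Lemma 5.2.** *Let $X$ and $Y$ be tame vectors held by Alice and Bob. If $\Pi$ is the transcript of a deterministic protocol with at most $\ell$ bits, where $\ell\ge1$, then*
$$
\mathbb E\big[\mathbb E[\langle X,Y\rangle\mid\Pi]^2\big]=O(\ell).
$$

*Proof.* We use the following bound for a real random variable $W$ and any $\zeta>0$:
$$
\operatorname{Ent}(\lfloor W\rfloor)\le\zeta\operatorname{Var}W+C_\zeta.\tag{3}
$$
Here $\operatorname{Ent}$ is Shannon entropy, and $C_\zeta$ depends only on $\zeta$. To prove (3), bound the entropy by the cross-entropy with the distribution on $\mathbb Z$ proportional to $e^{-\zeta(z-\mathbb EW)^2/2}$.

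By Jensen's inequality, it suffices to prove the lemma for a protocol that reveals more. Let $\Lambda\ge256$ be a large constant. Write $a$ and $a'$ for the conditional means of $X$ and $Y$ given the current transcript. The new protocol has $2\ell$ alternating turns. In her turn Alice does the following.

1. She sends $\lfloor\langle X,a'\rangle\rfloor$.
2. She sends the next bit of the original protocol, if it is hers to send.
3. While some unit vector $\xi$ gives $\langle X,\xi\rangle$ conditional variance above $\Lambda$, she sends $\lfloor\langle X,\xi\rangle\rfloor$ for one such $\xi$, chosen as a function of the transcript.

Bob's turns are symmetric. Each message of type 3 shrinks a finite support, so the loop ends. The original protocol is completed within the $2\ell$ turns.

Let $\mathcal H$ be the entropy of the new transcript, and let $\mathcal S=\mathbb E\|a\|^2+\mathbb E\|a'\|^2$ at its end. Each leaf is a rectangle, and each side of it has at least the probability of the leaf. So tameness gives
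$$
\mathcal S\le64(\mathcal H+\ln4).\tag{4}
$$
Both conditional means are martingales starting at zero. Their expected squared increments sum to $\mathcal S$, whether increments are taken over messages or over turns.

Suppose turn $i$ is Alice's, and let $V_i$ be the conditional variance of $\langle X,a'\rangle$ at its start. Write $a'=a'_{\rm old}+w$, where $w$ is the change during Bob's preceding turn, or zero if there was none. Either $a'_{\rm old}=0$, or Alice has already sent $\lfloor\langle X,a'_{\rm old}\rangle\rfloor$. The conditional covariance of $X$ is at most $\Lambda I$, since this held initially and after her last turn, and Bob's messages do not affect it. Thus $V_i\le\frac12+2\Lambda\|w\|^2$. The same holds in Bob's turns, so
$$
\sum_i\mathbb EV_i\le\ell+2\Lambda\mathcal S.\tag{5}
$$

We now bound $\mathcal H$ by the chain rule.

- A message of type 3 in a direction of variance $\nu>\Lambda$ moves the sender's mean by expected squared length at least $\nu-1/4\ge\nu/2$. By (3) with $\zeta=1/1024$, its entropy is at most $\nu/512$ if $\Lambda$ is large enough. These messages contribute at most $\mathcal S/256$.
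- By (5), and (3) with $\zeta=1/(512\Lambda)$, messages of type 1 contribute at most $\mathcal S/256+O(\ell)$.
- Messages of type 2 contribute $O(\ell)$.

Hence $\mathcal H\le\mathcal S/128+O(\ell)$. With (4), this gives $\mathcal S=O(\ell)$.

Finally, the conditional mean of $\langle X,Y\rangle$ equals $\langle a,a'\rangle$, by conditional independence. It is a martingale starting at zero. Its expected squared increment in turn $i$ is at most $\mathbb EV_i$. The lemma follows from (5). ∎

Let $f$ be a total Boolean function. By repetition and averaging, there is an integer $c\ge1$ with $c=O(R(f))$ and the following property.

> $(\ast)$ For every input distribution and every integer $j\ge1$, some deterministic protocol with at most $jc$ bits computes $f$ with error at most $2^{-10j}$.

**Corollary 5.3.** *If $X$ and $Y$ are tame, then $|\mathbb E[f\cdot\langle X,Y\rangle]|=O(\sqrt c)$.*

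*Proof.* Let $h_j$ be the output of the $j$-th protocol in $(\ast)$, and let $h_0=0$. On the finite support we have $h_j=f$ for large $j$. So $f=\sum_{j\ge1}(h_j-h_{j-1})$ there.

The $j$-th term is determined by a transcript of at most $2jc$ bits, and its $L_2$ norm is $O(2^{-5j})$. By Lemma 5.2 and the Cauchy–Schwarz inequality, it contributes $O(2^{-5j}\sqrt{jc})$. Sum over $j$. ∎

## 6 The Lower Bound

We prove the bound for a promise that may be much narrower than that of Gap Hamming.

**Theorem 6.1** (Lower bound). *Let $1\le k<n/2$. Suppose $f\colon\{\pm1\}^n\times\{\pm1\}^n\to\{0,1\}$ equals $0$ when $\operatorname{dist}(x,y)\le k$ and equals $1$ when $\operatorname{dist}(x,y)\ge n-k$. Then*
$$
R(f)=\Omega\bigg(\Big(\frac{k^2}{n\log(n/k)}\Big)^{2/3}\bigg).
$$

The claim is trivial for $k<2$, so assume $k\ge2$. We may assume that $f=1$ on at least half of all pairs. Otherwise replace $f(x,y)$ by $1-f(x,-y)$, which satisfies the same hypotheses. Take $c$ as in $(\ast)$, and put
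$$
K=64(c+2),\qquad\lambda=\frac{k}{8n}.
$$

### 6.1 The potential

For a nonempty set $A\subseteq\{\pm1\}^m$, define
$$
\theta(A)=\max_{u\in\mathbb R^m}\Big(\min_{x\in A}\langle u,x\rangle-\|u\|^2\Big),\qquad
\Psi(A)=\ln\frac{2^m}{|A|}-\theta(A).
$$
The term $\theta$ rewards a set for lying in a halfspace far from the origin.

**Lemma 6.2.** *Let $\bar x$ be the mean of $A$.*

1. *$\Psi(A)\ge\|\bar x\|^2/4$, and $\Psi(\{\pm1\}^m)=0$.*
2. *If $\emptyset\ne A'\subseteq A$, then $\Psi(A')\le\Psi(A)+\ln(|A|/|A'|)$.*
3. *Let $\alpha$ be a random sign with mean $\bar x_i$. Let $A_\alpha\subseteq\{\pm1\}^{m-1}$ consist of the strings in $A$ with $x_i=\alpha$, with that coordinate deleted. Then $\mathbb E\Psi(A_\alpha)\le\Psi(A)-\bar x_i^2/4$.*

*Proof.* Let $\phi(z)=\frac{1+z}2\ln(1+z)+\frac{1-z}2\ln(1-z)$, so that $\phi(z)\ge z^2/2$. Subadditivity of entropy gives $\ln(2^m/|A|)\ge\sum_i\phi(\bar x_i)\ge\|\bar x\|^2/2$. Also
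$$
0\le\theta(A)\le\max_u\big(\langle u,\bar x\rangle-\|u\|^2\big)=\|\bar x\|^2/4.
$$
This proves item 1. Item 2 holds because $\theta(A')\ge\theta(A)$.

For item 3, let $u$ attain $\theta(A)$. Deleting its $i$-th coordinate shows that $\theta(A_\alpha)\ge\theta(A)-u_i\alpha+u_i^2$. Therefore
$$
\Psi(A_\alpha)\le\Psi(A)-\ln(1+\alpha\bar x_i)+u_i\alpha-u_i^2 .
$$
The last three terms have expectation $-\phi(\bar x_i)+u_i\bar x_i-u_i^2\le-\bar x_i^2/4$. ∎

A *state of order $m$* consists of a set $U$ of $m$ free coordinates, two fixed strings $x^\circ,y^\circ$ on the other coordinates, and nonempty sets $A,B\subseteq\{\pm1\}^U$. It describes a rectangle of inputs. Its *error* $\rho$ is the fraction of this rectangle on which $f=0$. The state is *admissible* if $\rho\le1/2$. Its potential is
$$
\Phi=\Psi(A)+\Psi(B)+K\rho+\lambda\operatorname{dist}(x^\circ,y^\circ).
$$
All four terms are nonnegative. Let $\Phi_m$ be the least potential of an admissible state of order $m$, or infinity if there is none. The full rectangle shows that $\Phi_n\le K/2$.

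### 6.2 Proof of Theorem 6.1

The theorem follows from the next lemma, which we prove in Section 6.3.

**Lemma 6.3** (Progress). *There is an absolute constant $C$ such that, if $m\ge1$ and $\Phi_m\le m/32$, then*
$$
\Phi_{m-1}\le\Phi_m+\frac{\lambda^2}2+\frac{Cc^{3/2}}m .
$$

Let $m_0=\lfloor k/2\rfloor$. Suppose for a contradiction that
$$
\frac K2+Cc^{3/2}\ln\frac n{m_0}\le\frac{k^2}{128n}.\tag{6}
$$
We have $n\lambda^2/2=k^2/(128n)$. Downward induction with Lemma 6.3 gives $\Phi_m\le k^2/(64n)$ for all $m\ge m_0$. The lemma applies at each step, because $k^2/(64n)\le k/64\le m/32$ for $m>m_0$.

In a minimizing state of order $m_0$, the fixed strings differ in at most $\Phi_{m_0}/\lambda\le k/8$ places. Every pair in its rectangle therefore has distance at most $k/8+m_0\le k$. So its error is $1$, which contradicts admissibility.

Thus (6) fails, and $c^{3/2}\log(n/k)=\Omega(k^2/n)$. ∎

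### 6.3 Proof of the Progress Lemma

Fix an admissible state of order $m$ with least potential. Let $X$ and $Y$ be independent and uniform on $A$ and $B$, with means $\bar x$ and $\bar y$.

**Claim 6.4.** $\rho\le1/32$.

*Proof.* Apply $(\ast)$ with $j=1$ to the uniform distribution on the rectangle. The leaves with output $1$ have total probability at least $1/2-2^{-10}$. Those among them on which $f=0$ with conditional probability above $1/64$ have total probability at most $1/16$.

So some leaf has probability at least $2^{-c-2}$ and gives a state with error at most $1/64$. By minimality and Lemma 6.2(2), we have $K(\rho-1/64)\le(c+2)\ln2$. The claim follows from the choice of $K$. ∎

**Claim 6.5.** *The vectors $X-\bar x$ and $Y-\bar y$ are tame.*

*Proof.* We treat $X$. Let $A'\subseteq A$ have relative size $\pi>0$, and let $\rho'$ be the error of $A'\times B$. We first show that
$$
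\rho'\le\rho+1/K.\tag{7}
$$
Suppose $\rho'>\rho$, so that $\pi<1$. Removing $A'$ from $A$ lowers the error by $\pi(\rho'-\rho)/(1-\pi)$. It raises $\Psi(A)$ by at most $\ln\frac1{1-\pi}\le\frac\pi{1-\pi}$. Minimality gives (7). In particular, every $A'\times B$ is admissible, by Claim 6.4.

Let $u$ attain $\theta(A)$. For a unit vector $\xi$ and $z\ge0$, take
$$
A'=\{x\in A:\langle\xi,x-2u\rangle\ge z\},
$$
and suppose that it is nonempty. The vector $u+z\xi/2$ shows that $\theta(A')\ge\theta(A)+z^2/4$. Minimality and (7) give $0\le\ln(1/\pi)-z^2/4+1$. Hence
$$
\Pr[\langle\xi,X-2u\rangle\ge z]\le e^{1-z^2/4}.
$$
Integrating this tail gives $\mathbb E\exp(\langle\xi,X-2u\rangle_+^2/8)\le1+e<4$.

For an event $E$, choose $\xi$ in the direction of $\mathbb E[X-2u\mid E]$. Jensen's inequality gives
$$
\|\mathbb E[X\mid E]-2u\|^2\le8\ln(4/\Pr[E]).
$$
Apply this to $E$ and to the whole space. By the triangle inequality, $\|\mathbb E[X\mid E]-\bar x\|^2\le32\ln(4/\Pr[E])$. ∎

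Let $I$ be the set of free coordinates with $|\bar x_i|\le1/2$ and $|\bar y_i|\le1/2$. By Lemma 6.2(1), at most $4(\|\bar x\|^2+\|\bar y\|^2)\le16\Phi_m\le m/2$ free coordinates lie outside $I$.

Choose $i\in I$ uniformly. Draw signs $\alpha,\beta$ with means $\bar x_i,\bar y_i$, coupled so that $\Pr[\alpha\ne\beta]=|\bar x_i-\bar y_i|/2$. Fix $x_i=\alpha$ and $y_i=\beta$. This gives a state of order $m-1$ with sets $A_\alpha$ and $B_\beta$. It contains at least a $1/16$ fraction of the old rectangle, so its error $\rho_{\rm new}$ is at most $16\rho\le1/2$. Every outcome is therefore admissible, and it suffices to bound the expected potential.

For each $i$, Lemma 6.2(3) bounds the expected change in the terms other than $K\rho$ by
$$
-\frac{\bar x_i^2+\bar y_i^2}4+\frac{\lambda|\bar x_i-\bar y_i|}2\le\frac{\lambda^2}2 .
$$

To compute the change in the error, use the identity
$$
\frac{\mathbf 1[X_i=\alpha]}{\Pr[X_i=\alpha]}=1+\frac{(\alpha-\bar x_i)(X_i-\bar x_i)}{1-\bar x_i^2}
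$$
and its analogue for $Y$. Multiply the two identities and average over $(\alpha,\beta)$. The linear terms vanish, and we obtain
$$
\mathbb E[\rho_{\rm new}\mid i]=\rho-\kappa_i\,\mathbb E\big[f\cdot(X_i-\bar x_i)(Y_i-\bar y_i)\big],\qquad
\kappa_i=\frac{\operatorname{Cov}(\alpha,\beta)}{(1-\bar x_i^2)(1-\bar y_i^2)} .
$$
The Cauchy–Schwarz inequality gives $|\kappa_i|\le4/3$.

Let $D$ be the diagonal matrix with entries $\frac34\kappa_i$ on $I$ and zero elsewhere. By Claim 6.5, both $X-\bar x$ and $D(Y-\bar y)$ are tame. Corollary 5.3 yields
$$
\mathbb E\rho_{\rm new}-\rho=-\frac4{3|I|}\,\mathbb E\big[f\cdot\langle X-\bar x,\ D(Y-\bar y)\rangle\big]\le O\Big(\frac{\sqrt c}m\Big).
$$
Since $K=O(c)$, Lemma 6.3 follows. ∎

## 7 Applications and Extensions

### 7.1 Communication and parity queries

**Corollary 7.1.** *The canonical communication complexity of Gap Hamming is $\Omega(n^{2/3})$ and at most $n^{3/4}2^{O(\sqrt{\log n})}$.*

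*Proof.* For the lower bound, use Theorem 6.1 with $k=\lfloor n/3\rfloor$. For the upper bound, take $x,y\in\{0,1\}^n$. Apply the ternary case of Theorem 4.1 to $v=x-y$, with $t=n/2$ and $\varepsilon=1/3$. ∎

A parity query to $x\oplus y$ costs two bits of communication. Hence canonical parity decision trees for approximate majority need $\Omega(n^{2/3})$ queries, which improves on [Gav24].

**Corollary 7.2.** *Every partial Boolean function on pairs of $n$-bit strings with public-coin complexity $O(1)$ has a canonical protocol with $n^{3/4+o(1)}$ bits.*

*Proof.* We use the standard reduction to Gap Hamming. By Newman's argument, there are $m=\Theta(n)$ deterministic protocols of constant cost, of which at least $0.6m$ accept each yes-instance and at most $0.4m$ accept each no-instance. List their accepting rectangles, and pad the list with empty rectangles to a length $n'$ with $m\le n'=O(m)$.

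Let $a,a'\in\{0,1\}^{n'}$ indicate which of these rectangles are compatible with Alice's input and with Bob's input. The number of accepting protocols is $\langle a,a'\rangle$. The strings $(a,\mathbf 1-a,0)$ and $(a',0,\mathbf 1-a')$ have distance $2n'-2\langle a,a'\rangle$. Apply the ternary case of Theorem 4.1 with $t=2n'-m$ and $\varepsilon=0.2m/t$, and negate the answer. ∎

### 7.2 Norms in data streams

A turnstile stream consists of additive updates to a vector $v\in\mathbb Z^n$. We measure space by the number of bits of state kept between updates.

**Corollary 7.3.** *For fixed $\varepsilon>0$ and polynomially bounded entries, $\|v\|$ has a canonical $(1+\varepsilon)$-approximation from $n^{4/5+o(1)}$ linear measurements in $O(\log n)$ rounds. This gives a nonuniform turnstile algorithm with $O(\log n)$ passes and space $n^{4/5+o(1)}$.*

*Proof.* Run the general case of Theorem 4.1 in parallel at the scales $t_i=(1+\varepsilon)^i/2$, for $i=0,1,\dots$, until $(1-\varepsilon)t_i\ge nM^2$. There are $O(\log n)$ scales. Amplify each test to error $1/n$.

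Let $i$ be the first index whose canonical answer is $0$. If $i=0$, then $v=0$. Otherwise $(1-\varepsilon)t_{i-1}<\|v\|^2<(1+\varepsilon)t_i$. Output $0$ or $\sqrt{t_i}$ accordingly, and rescale $\varepsilon$.

Each round is one pass. The state holds the measurement values and the index of one of $O(n\log n)$ random seeds, chosen by Newman's argument. ∎

**Corollary 7.4.** *Let $0<p<\infty$ and $1\le B\le n/4$. Suppose a canonical turnstile algorithm with $P$ passes and space $S$ returns a value in $[\|v\|_p^p,\,B\|v\|_p^p]$. Then*
$$
PS=\Omega\Big(\big(n/(B^2\log(2B))\big)^{2/3}\Big).
$$
*The same holds for the number of nonzero coordinates. In insertion-only streams, canonical approximation of the number of distinct elements within any fixed factor below $2$ requires $PS=\Omega(n^{2/3})$. These bounds hold even if the algorithm has free access to a random string.*

*Proof.* Alice inserts $x\in\{0,1\}^n$ and Bob deletes $y\in\{0,1\}^n$. They simulate the algorithm with $O(PS)$ bits. Both $\|v\|_p^p$ and the number of nonzero coordinates equal $\operatorname{dist}(x,y)$. For $k=\lfloor n/(B+2)\rfloor$ we have $Bk<n-k$. So comparing the canonical output with $Bk$ defines a total function to which Theorem 6.1 applies.

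For insertion-only streams, Alice inserts the items $(i,x_i)$ and Bob inserts the items $(i,y_i)$. There are $n+\operatorname{dist}(x,y)$ distinct items. An approximation within a factor $2-\gamma$ separates distance at most $k=\lfloor\gamma n/4\rfloor$ from distance at least $n-k$. Apply Theorem 6.1 again. ∎
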